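\documentclass{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{theorem}{section}

\newcommand\cB{{\mathcal B}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\act{{\rm act}}
\newcommand\sm{\setminus}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ent}{Ent}

\title{A polynomial algorithm for matroid matching\\ in algebraic and pseudomodular matroids}
\author{Claude}
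\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lov\'asz solved the matching problem for linear matroids around 1980 by giving both a min-max formula and a polynomial algorithm. Dress and Lov\'asz carried the formula over to algebraic matroids in 1987, and Hochst\"attler and Kern to all pseudomodular matroids in 1989. We supply an algorithm to go with these formulae. We show that a maximum matching can be found in deterministic polynomial time in every matroid which embeds in a pseudomodular matroid, and hence in every algebraic matroid in every characteristic. The algorithm needs only an independence oracle for the given matroid and has no access to the embedding. It also solves the matching problem for all entropic matroids.
\end{abstract}

\paragraph{MSC classes:} 05B35, 06C10, 68Q25, 90C27

\section{Introduction}

Let $\cM=(V,r)$ be a matroid on a finite set $V$ and let $E$ be a family of subsets of $V$ of size at most two, which we call \emph{lines}. A set $X\subseteq E$ is a \emph{matching} if the union of its lines has rank $2|X|$. The \emph{matroid matching problem} asks for a matching of the largest possible size $\nu(E)$. For example, if $\cM$ is a free matroid then this is the matching problem for the graph $(V,E)$. If $\cM=\cM_1\oplus\cM_2$ and the lines pair off the elements of the two summands, then it is the matroid intersection problem.

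In an arbitrary matroid the problem requires exponentially many independence tests \cite{JK,Lov3}, although it has an approximation scheme \cite{LSV}. For linear matroids, Lov\'asz \cite{Lov1,Lov2,Lov3} found a polynomial algorithm and proved that
\begin{equation}\label{eq:minmax}
\nu(E)=\min\left(r(K)+\sum_{i=1}^t\left\lfloor\frac{r(K\cup E_i)-r(K)}{2}\right\rfloor\right),
\end{equation}
where $K$ ranges over the subspaces of the ambient vector space and $\{E_1,\dots,E_t\}$ over the partitions of $E$. Faster algorithms followed, see for example \cite{GS,HI,OV}, as did an algorithm for the weighted problem \cite{IK}. All of these work with a matrix which represents $\cM$.

Dress and Lov\'asz \cite{DL} traced \eqref{eq:minmax} to the \emph{double circuit property}. They verified this property for full algebraic matroids, whose ground set is an entire algebraically closed field, and so extended \eqref{eq:minmax} to algebraic matroids. Bj\"orner and Lov\'asz \cite{BL} placed the full algebraic matroids in the larger family of \emph{pseudomodular} matroids, and Hochst\"attler and Kern \cite{HK} proved \eqref{eq:minmax} for this family. More recently, Jackson, Nixon and Smith \cite{JNS} showed that pseudomodular matroids satisfy a $k$-fold analogue of the double circuit property for every $k$.

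These results do not by themselves give an algorithm for a matroid $\cM$ which is embedded in a full matroid. The flat $K$ in \eqref{eq:minmax} is built by contracting one point of the full matroid after another, and these points need not belong to $V$. An independence oracle for $\cM$ cannot be asked about them. For an algebraic matroid they are new field elements, each constructed from the previous ones. In characteristic zero one can use derivations to pass to a linear representation, but in positive characteristic there may be no such representation. To our knowledge, no polynomial algorithm for matching in algebraic matroids has been given.

\subsection{Main results}

We show that the missing points never have to be found: it is enough that they exist. A matroid $\cM=(V,r)$ is \emph{entropic} if there are finitely valued random variables $(\xi_v)_{v\in V}$ such that, for a suitable base of logarithms, $r(A)$ is the joint entropy of $(\xi_v)_{v\in A}$ for all $A\subseteq V$. This family contains the multilinear matroids and the matroids of ideal secret sharing schemes, see \cite{Mat}.

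\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a set of lines $E$ and an independence oracle for $\cM$, finds a maximum matching in time polynomial in $|E|$ whenever $\cM$ is a restriction of a pseudomodular matroid or is entropic.
\end{theorem}

The pseudomodular matroid may be infinite. Neither it nor the random variables form part of the input. Since full algebraic matroids are pseudomodular \cite{BL,DL}, we obtain the following.

\begin{corollary}\label{cor:alg}
The matching problem for algebraic matroids, over any field, can be solved in polynomial time using an oracle for algebraic independence.
\end{corollary}

The algorithm maintains a connected family of matchings of the same size. A procedure which uses only exchanges, and works in every matroid, either finds a larger matching or splits the lines into classes (Proposition~\ref{prop:split}). We prove that any such splitting comes from a flat of the extension whose contraction decouples the classes (Proposition~\ref{prop:kernel}). We would like to contract this flat and recurse, but we cannot compute it. Instead we show that a short list of subsets of $V$ can stand in for it, and that the list grows only additively with the depth of the recursion. When the recursion fails it enlarges the family of matchings, and this can happen only polynomially often (Lemma~\ref{lem:rounds}).

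Several ingredients are due to Lov\'asz \cite{Lov2,Lov3}: flowers, the use of a family of matchings, and the measurement of progress by the intersection of their spans together with a partition of the lines. Contracting the kernels of double circuits is the basis of \cite{DL,Lov2}, see also \cite{MPS}. The pseudo-intersections on which our analysis rests come from \cite{BL,DL}.

Section~\ref{sec:prelim} collects the facts we need about pseudomodularity and flowers. We describe the splitting procedure in Section~\ref{sec:split} and construct the associated flat in Section~\ref{sec:kernel}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:alg}, and Section~\ref{sec:conc} gives a consequence and some open problems.

\section{Preliminaries}\label{sec:prelim}

We follow \cite{Oxl} for standard matroid terminology. A set of lines is identified with its union whenever we take a rank or a closure. We put $n=|E|$, and discard all elements of $V$ which lie in no line. The rank of a subset of $V$ can then be computed with at most $2n$ independence tests.

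\subsection{Skew sets}

A \emph{polymatroid} $(S,r)$ is a set $S$ with a non-decreasing submodular function $r\colon 2^S\to\mathbb R$ such that $r(\emptyset)=0$. Our polymatroids are either finite or are matroids of finite rank. We write $r(A|B)=r(A\cup B)-r(B)$ and $\cl(B)=\{x\in S: r(x|B)=0\}$. A \emph{flat} is a set which equals its closure.

Sets $A_1,\dots,A_m$ are \emph{skew over} $C$ if $r(\bigcup_i A_i|C)=\sum_i r(A_i|C)$. For two sets $A,B$ this says that $r(A|B\cup C)=r(A|C)$.

\begin{lemma}\label{lem:skew}
Suppose $A$ and $B$ are skew over $C$. Let $A',A''\subseteq\cl(A\cup C)$ and $B',B''\subseteq\cl(B\cup C)$. Then:
\begin{enumerate}
\item[(a)] $A''$ and $B''$ are skew over $C\cup A'\cup B'$;
\item[(b)] $\cl(C\cup A\cup B')\cap\cl(C\cup A'\cup B)=\cl(C\cup A'\cup B')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $\iota(A,B|C)=r(A|C)-r(A|B\cup C)$ is non-negative, symmetric in $A$ and $B$, and unchanged when $A$ is replaced by $\cl(A\cup C)$. It satisfies $\iota(A_1\cup A_2,B|C)=\iota(A_1,B|C)+\iota(A_2,B|C\cup A_1)$. Hence it cannot increase when we shrink either argument or add a part of either argument to $C$. This gives (a). By (a), $A$ and $B$ are skew over $C'=C\cup A'\cup B'$. Applying (a) again, any element $x$ of the left side of (b) is skew to itself over $C'$, so $r(x|C')=0$. The reverse inclusion is clear.
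\end{proof}

We will often use the following case of (a): if $C\subseteq\cl(B)$ and $r(A|C)=r(A|B)$, then the same equality holds for every subset of $A$.

\subsection{Pseudomodular and entropic matroids}

A matroid of finite rank is \emph{pseudomodular} if any flats $X,Y,Z$ with $r(Z|X)=r(Z|Y)=r(Z|X\cup Y)$ satisfy
\[
r\big(\cl(X\cup Z)\cap\cl(Y\cup Z)\big)-r(X\cap Y)=r(Z|X).
\]

\begin{definition}
A polymatroid \emph{has pseudo-intersections} if, for all sets $A$ and $B$, there is a least flat $Q\subseteq\cl(B)$ with $r(A|Q)=r(A|B)$. We denote this flat by $Q(A,B)$.
\end{definition}

It follows from the definition that, whenever $C\subseteq\cl(B)$,
\begin{equation}\label{eq:Q}
r(A|C)=r(A|B)\iff Q(A,B)\subseteq\cl(C)\iff Q(A,B)=Q(A,C).
\end{equation}

\begin{lemma}[\cite{BL}]\label{lem:BL}
Every pseudomodular matroid has pseudo-intersections.
\end{lemma}

\begin{proof}
Let $X,Y\subseteq\cl(B)$ be flats with $r(A|X)=r(A|Y)=r(A|B)$. Then $r(A|X\cup Y)$ has the same value. Pseudomodularity with $Z=\cl(A)$ gives $r(A|X\cap Y)\leq r(A|B)$, and submodularity gives the reverse inequality. The flats in question are therefore closed under intersection, and one of minimum rank is the least.
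\end{proof}

In a full linear matroid $Q(A,B)$ is just $\cl(A)\cap\cl(B)$. Our first example shows that algebraic matroids behave differently.

\begin{example}
Let $x,y,a_1,\dots,a_4$ be algebraically independent and consider the lines $e_i=\{a_i,a_ix+y\}$ in a full algebraic matroid. Any two of them form a matching which spans $K=\cl(\{x,y\})$, and $r(e_i|K)=1$ for all $i$. Thus $K$ shows that $\nu=2$. In a vector space, $K$ would meet each $\cl(e_i)$ in a point. Here the locus of $e_i$ over $K$ is the curve $v=xu+y$, and any field over which this curve is defined contains both $x$ and $y$. Hence $Q(e_i,K)=K$, and $K$ has no point in common with any $\cl(e_i)$.
\end{example}

We treat the two cases of Theorem~\ref{thm:main} together. We write $\Ent$ for entropy and $\xi_A$ for $(\xi_v)_{v\in A}$.

\begin{definition}
A finite matroid $\cM=(V,r)$ is \emph{admissible} if either
\begin{enumerate}
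\item[(A)] it is a restriction of a matroid of finite rank which has pseudo-intersections, or
\item[(B)] there are finitely valued random variables $\xi_0$ and $(\xi_v)_{v\in V}$ such that, for some base of logarithms, $r(A)=\Ent(\xi_A|\xi_0)$ for all $A\subseteq V$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:adm}
Admissibility is preserved by restriction, contraction and the addition of a coloop. Every admissible matroid is a restriction of a polymatroid which has pseudo-intersections.
\end{lemma}

\begin{proof}
Consider case (A). After contracting $F$, the pseudo-intersections are given by $\cl(F\cup Q(A,B\cup F))$. After adding a coloop $c$, they are given by $Q(A-c,B-c)\cup(A\cap B\cap\{c\})$.

In case (B), we contract $F$ by adjoining $\xi_F$ to $\xi_0$, and we represent a coloop by an independent variable of entropy one. For the last assertion, take a finite sample space in which all points have positive probability. Extend $V$ by one new variable for each partition of this space, and define $r$ by the same formula. Given $A$ and $B$, let $\zeta$ be the conditional distribution of $\xi_A$ given $(\xi_0,\xi_B)$, viewed as a random variable. A flat $Q\subseteq\cl(B)$ satisfies $r(A|Q)=r(A|B)$ if and only if $\xi_A$ and $\xi_B$ are independent given $(\xi_0,\xi_Q)$. This holds if and only if $\zeta$ is a function of $(\xi_0,\xi_Q)$. So $Q(A,B)$ is the closure of the partition defined by $\zeta$. (This is the classical minimal sufficient statistic.)
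\end{proof}

We refer to the matroid in (A), or the polymatroid just constructed in case (B), as the \emph{extension} of $\cM$.

\subsection{Flowers and networks}

A \emph{$k$-matching} is a matching with $k$ lines. It \emph{exposes} a line $g$ if it does not span $g$. A \emph{$k$-flower} is a set of $k+1$ lines of rank $2k+1$. A \emph{$k$-state} is a $k$-matching or a $k$-flower, so every $k$-state $W$ has rank $|W|+k$. If a $k$-matching $X$ exposes $g$, then $X+g$ is either a $(k+1)$-matching or a $k$-flower. We omit $k$ when it is understood. In particular, the matchings of a $k$-flower are the $k$-matchings it contains.

\begin{lemma}\label{lem:core}
Let $Z$ be a flower. Then $Z$ has a unique minimal subset $C(Z)$ which is not a matching. For $g\in Z$, the set $Z-g$ is a matching if and only if $g\in C(Z)$, and in this case it exposes $g$. If $A\subseteq Z$ meets $C(Z)$, then $A$ is a flower after contracting $Z\sm A$, and its minimal non-matching is $C(Z)\cap A$.
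\end{lemma}

\begin{proof}
The function $2|A|-r(A)$ is non-decreasing and supermodular, and takes the values $0$ and $1$ on subsets of $Z$. Hence the subsets on which it equals $1$ are closed under intersection. This gives $C(Z)$ and the second assertion. For the last, $Z\sm A$ is a matching, so $A'\subseteq A$ is a matching in the contraction if and only if $A'\cup(Z\sm A)$ does not contain $C(Z)$.
\end{proof}

We call $C(Z)$ the \emph{core} of $Z$.

\begin{definition}
A \emph{network} is a non-empty family of $k$-states which contains all matchings of each of its flowers, and which is connected when each flower is joined to its matchings. It \emph{covers} a set of lines $H$ if every line of $H$ is in the core of one of its flowers.
\end{definition}

\section{Splitting a set of lines}\label{sec:split}

In this section we work in an arbitrary matroid, whose rank function we denote by $f$. We are given a set $H$ of at most $n$ lines with $f(H)\geq 2k+2$, and a network $\cF$ of $k$-states in $H$ which covers $H$. We describe the \emph{splitting procedure}, which has four steps.

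A $k$-matching $X$ is a \emph{witness} for a pair of lines $\{e,e'\}$ if $f(X+e+e')=2k+2$. The procedure keeps a list of \emph{recorded} pairs, each with a witness. To \emph{inspect} a $k$-matching $X$, we first test whether $X+e$ is a $(k+1)$-matching for some $e\in H$. If so, we stop and return it. We then test whether $X$ is a witness for an unrecorded pair. If so, we record this pair and restart from Step~1, keeping the list.

Each run begins by inspecting the matchings of $\cF$. Whenever the run forms a flower, it immediately inspects all matchings of that flower. There are at most $\binom n2$ restarts. In what follows we describe a run up to the moment, if any, at which it is interrupted by an inspection.

\medskip\noindent\textbf{Step 1.} For each recorded pair $\{e,e'\}$, with witness $W$, and each line $g\in H\sm\{e,e'\}$, we find a witness for $\{g,e\}$ or $\{g,e'\}$. Start with a matching $X\in\cF$ which exposes $g$. If $X+g$ fails to span $e$ or $e'$, then $X$ is the required witness. Otherwise, since $f(W+e+e')>f(X+g)$, some $h\in W$ is not spanned by $X+g$. The core of the flower $X+h$ contains a line $x\notin W$. Replace $X$ by $X+h-x$ and repeat. The new matching exposes $g$ since $f(X+h+g)>f(X+h)$, and it has more lines in common with $W$.

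\medskip
If Step~1 is completed, then the relation `$e=e'$ or $\{e,e'\}$ is not recorded' is an equivalence relation on $H$. Let $E_1,\dots,E_m$ be its \emph{classes}. Every inspected matching $X$ satisfies $f(e|X)\leq1$ for all $e\in H$ and is a witness only for recorded pairs. Hence
\begin{equation}\label{eq:one}
f(E_j|X)\leq 1\quad\text{for all }j.
\end{equation}
In particular $m\geq2$, because $f(H|X)\geq 2$.

\begin{lemma}\label{lem:move}
Suppose that an inspected matching $X$ exposes a line of $E_j$, and that a line $h$ is not spanned by $X\cup E_j$. Form the flower $X+h$ and let $X'$ be any of its matchings. Then $C(X+h)\cap E_j=\emptyset$, the matching $X'$ exposes a line of $E_j$, and $f(E_j|W\sm E_j)$ has the same value for $W=X$, $X+h$ and $X'$.
\end{lemma}

\begin{proof}
We have $f(X\cup E_j)=2k+1$ and $f((X+h)\cup E_j)=2k+2$. Since $f(X+h)=f(X')+1$, this gives $f(X'\cup E_j)\geq2k+1$, and equality holds by \eqref{eq:one}. Hence the line removed from $X+h$ to obtain $X'$ is not in $E_j$, and the core avoids $E_j$. The three values all equal $2k+1-2|X\sm E_j|$.
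\end{proof}

We call the passage from $X$ to $X'$ an \emph{$E_j$-move}. It does not change $X\cap E_j$. An \emph{$\emptyset$-move} is the passage from $X$ to any matching of any flower $X+h$.

\begin{lemma}\label{lem:sync}
\begin{enumerate}
\item[(a)] Suppose that the inspected matchings $X$ and $X'$ each expose a line of $E_j$. Then we can make them agree outside $E_j$ by applying $O(n^2)$ $E_j$-moves to them.
\item[(b)] Suppose only that, for each line, we know a $k$-matching which exposes it. Given $k$-matchings $X$ and $X'$, we can either make them equal by applying $O(n^2)$ $\emptyset$-moves to them or find a $(k+1)$-matching.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=E_j$ in (a) and $A=\emptyset$ in (b). In (b) we stop if the addition of a line ever gives a $(k+1)$-matching. Put $T=X\sm A$ and $T'=X'\sm A$. The flats $\Phi=\cl(X\cup A)$ and $\Phi'=\cl(X'\cup A)$ have the same rank.

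If $\Phi\neq\Phi'$, then some $h\in T'$ is not contained in $\Phi$. The core of $X+h$ lies in $T+h$ and does not lie in the matching $T'$. We exchange $h$ for a line of $T\sm T'$, and $|T\triangle T'|$ decreases.

Suppose that $\Phi=\Phi'$ and $T\neq T'$. Let $y$ be the first line of $T\triangle T'$ in some fixed order. In (a), let $W$ be the witness for $\{e,y\}$, where $e$ is a fixed line of $A$. In (b), let $W$ be the known matching which exposes $y$. Then $A+y$ lies in $\Phi$ and $f(W\cup(A+y))>f(\Phi)$, so some $h\in W$ is not contained in $\Phi$. Let $C$ and $C'$ be the cores of $X+h$ and $X'+h$.

If one of these cores lies in $(T\cap T')+h$, then $C=C'$ by Lemma~\ref{lem:core}. We exchange $h$ for the same line of $C\sm W$ in both matchings. This preserves $T\triangle T'$, and hence $y$ and $W$, and it increases $|T\cap W|$. It can therefore happen at most $k$ times in succession. Otherwise we exchange $h$ for a line of $T\sm T'$ in $X$ and for a line of $T'\sm T$ in $X'$. Then $|T\triangle T'|$ decreases.
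\end{proof}

For each $j$, choose a flower of $\cF$ whose core meets $E_j$, and delete a line of $E_j$ in its core to obtain a matching $X^j\in\cF$. Put
\[
T^j=X^j\sm E_j\quad\text{and}\quad k_j=|X^j\cap E_j|.
\]
Then $f(E_j|T^j)=2k_j+1$. We call $T\subseteq H\sm E_j$ a \emph{$j$-frame} if it is joined to $T^j$ by a sequence of subsets of $H\sm E_j$ in which consecutive sets are nested and every set $T'$ satisfies $f(E_j|T')=2k_j+1$. By Lemma~\ref{lem:skew}(a), the function
\[
f_j(A)=f(A|T),\qquad A\subseteq E_j,
\]
is the same for all $j$-frames $T$. If one of the three sets $W\sm E_j$ in Lemma~\ref{lem:move} is a $j$-frame, then so are the other two.

\medskip\noindent\textbf{Step 2.} For all $i\neq j$, choose $e\in E_j$ and $y\in E_i$, and let $W$ be the witness for $\{e,y\}$. Start with $X=X^j$. As long as $X\cup E_j$ spans $y$, some $h\in W$ is not spanned by $X\cup E_j$, and we make an $E_j$-move which exchanges $h$ for a line outside $W$. After at most $k$ moves $y$ is not spanned by $X\cup E_j$, and we form the flower $X+y$.

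Let $\cF^j$ consist of the flowers formed in this step for a given $j$, together with their matchings. Put $\cF^+=\cF\cup\cF^1\cup\dots\cup\cF^m$. Each $\cF^j$ is a network containing $X^j$, so $\cF^+$ is a network.

\medskip\noindent\textbf{Step 3.} For each flower $Z\in\cF^+$, each $i$ and each $e\in C(Z)\cap E_i$, apply Lemma~\ref{lem:sync}(a) to $Z-e$ and $X^i$.

\medskip\noindent\textbf{Step 4.} For each flower $Z\in\cF^+$ and all $e\in C(Z)\cap E_i$ and $g\in C(Z)\cap E_l$ with $i\neq l$, let $W$ be the witness for $\{e,g\}$ and proceed as follows. By \eqref{eq:one}, $Z$ spans $E_i\cup E_l$. Choose $h\in W$ not spanned by $Z$ and put $D=Z+h$. Lemma~\ref{lem:move} applies to the flower $D-e$ with the class $E_i$, and to the flower $D-g$ with the class $E_l$. If $e\in C(D-g)$, stop. Otherwise $C(D-g)\subseteq D-e$, so these two flowers have the same core. Choose $x\notin W$ in this core, replace $Z$ by $D-x$ and repeat.

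To see that we can repeat, note that $D-x-e$ and $D-x-g$ are inspected matchings, and that the first exposes $e$ because $f(D)>f(D-e)$. So $D-x$ is a flower whose core contains $e$ and $g$. It has more lines in common with $W$ than $Z$ does, so there are at most $k$ repetitions.

\medskip
The states formed in Steps~3 and~4 are not added to $\cF^+$. These steps are carried out only for the sake of the inspections, which guarantee (S2) and (S3) below.

\begin{proposition}\label{prop:split}
The splitting procedure takes time polynomial in $n$ and $|\cF|$. It returns either a $(k+1)$-matching, or classes $E_1,\dots,E_m$ with $m\geq2$ and networks $\cF^j$ of size $O(n^3)$ with the following properties.
\begin{enumerate}
\item[(S1)] If $W\in\cF^j$, then $|W\cap E_j|=k_j$ and $W\sm E_j$ is a $j$-frame. Every class other than $E_j$ meets the core of some flower of $\cF^j$.
\item[(S2)] If the core of a flower $Z\in\cF^+$ meets $E_i$, then $|Z\cap E_i|=k_i+1$ and $Z\sm E_i$ is an $i$-frame.
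\item[(S3)] If this core also meets $E_l$, where $l\neq i$, then there are flowers $Z=Z^0,\dots,Z^t$ and sets $D^s=Z^s+h_s$ such that $Z^{s+1}\subseteq D^s$ for $s<t$, all the sets $Z^s\sm E_i$ and $D^s\sm E_i$ are $i$-frames, and
\[
f(h_s|Z^s\sm E_l)=f(h_s|Z^s)\ \text{ for all } s,\qquad f\big(Z\cap E_i\,\big|\,D^t\sm(E_i\cup E_l)\big)=2k_i+1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The bounds are clear from the description. Consider a run which is not interrupted. Property (S1) follows from Step~2 and Lemma~\ref{lem:move}. Step~3 transforms $Z-e$ and $X^i$ by $E_i$-moves into matchings which agree outside $E_i$, and this gives (S2).

For (S3) take the sets constructed in Step~4. They all have the same intersection with $E_i$. The matchings $Z^s-e$ are related by $E_i$-moves with flowers $D^s-e$, so the assertion about frames follows from (S2). The core of $D^s-g$ lies in $D^s\sm E_l$, so $f(h_s|Z^s\sm E_l)=1=f(h_s|Z^s)$. Finally, $D^t\sm E_l$ is a flower whose core contains $e$, and Lemma~\ref{lem:core} gives the last equality.
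\end{proof}

\section{The kernel of a splitting}\label{sec:kernel}

From now on $\cM=(V,r)$ is admissible, and flats and closures are taken in its extension. Throughout this section $\cN$ is a network of $k_0$-states which covers $E$. For $H\subseteq E$ we put $\cN_H=\{W\cap H:W\in\cN\}$. We first define the objects on which the algorithm recurses.

\begin{definition}
A \emph{piece} is a triple $(H,k,\cL)$, where $\emptyset\neq H\subseteq E$ and $\cL$ is a non-empty list of pairs $(F,G)$ with $F\subseteq G\subseteq V$, such that:
\begin{enumerate}
\item[(P1)] the function $\rho(A)=r(A|G)$ on subsets $A\subseteq H$ is the same for all $(F,G)\in\cL$, and with respect to $\rho$ the family $\cN_H$ is a network of $k$-states which covers $H$;
\item[(P2)] if the core of a flower $Z\in\cN$ meets $H$, then $|Z\cap H|=k+1$ and $\rho(A)=r(A|Z\sm H)$ for all $A\subseteq H$;
\item[(P3)] if $H\neq E$, then $\rho(H)=2k+1$.
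\end{enumerate}
\end{definition}

The next definition is used only in the analysis.

\begin{definition}
Let $K$ be a flat. The pair $(H,K)$ \emph{separates} $\cN$ if, for every $W\in\cN$, we have $K\subseteq\cl(W)$ and the sets $W\cap H$ and $W\sm H$ are skew over $K$. We say that $K$ is a \emph{kernel} of the piece $(H,k,\cL)$ if:
\begin{enumerate}
\item[(K1)] $K\subseteq\cl(F)$ for all $(F,G)\in\cL$;
\item[(K2)] if $A\subseteq H$ and $r(A|F)=\rho(A)$ for all $(F,G)\in\cL$, then $r(A|K)=\rho(A)$;
\item[(K3)] $r(W|K)=\rho(W)$ for all $W\in\cN_H$;
\item[(K4)] $(H,K)$ separates $\cN$.
\end{enumerate}
\end{definition}

Conditions (K1) and (K2) express the sense in which $\cL$ stands in for $K$. The \emph{root} $(E,k_0,\{(\emptyset,\emptyset)\})$ is a piece with kernel $\cl(\emptyset)$.

Let $(H,k,\cL)$ be a piece with kernel $K$. Suppose that $F_0\subseteq F\subseteq G$ for some $(F_0,G)\in\cL$, and that $r(H|F)\geq2k+2$. Put $f=r(\cdot|F)$ and $\cF=\cN_H$. We have $r(\cdot|K)\geq f\geq\rho$ on subsets of $H$. By (K3) and Lemma~\ref{lem:skew}(a), these three functions agree on all subsets of members of $\cF$. So we can apply the splitting procedure to $f$, $H$ and $\cF$.

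Suppose that it returns classes $E_1,\dots,E_m$. For $W\in\cF^+$ we write $W_i=W\cap E_i$ and $W_J=\bigcup_{i\in J}W_i$. We call $i$ \emph{active} in $W$ if $|W_i|=k_i+1$, and we let $W_\act$ be the union of the sets $W_i$ with $i$ active. Put
\begin{equation}\label{eq:list}
\cL_j=\big\{(F\cup X_\act,\,F\cup(X\sm E_j)): X\text{ a matching of }\cF^j\big\}\ \cup\ \big\{(F'\cup T^j,\,G'\cup T^j):(F',G')\in\cL\big\}.
\end{equation}

\begin{proposition}\label{prop:kernel}
The triples $(E_j,k_j,\cL_j)$ are pieces. They have a common kernel $K'\supseteq K$, which satisfies $r(K'|K)=k-\sum_{j}k_j$.
\end{proposition}

\begin{proof}
We need two versions of several statements. Let $(R,\cG)$ denote either $(K,\cF)$ or $(F,\cF^+)$. In both cases $R\subseteq\cl(F)$, and $r(\cdot|R)$ agrees with $f$ on subsets of members of $\cG$.

\begin{claim}\label{clm:parts}
For all $W\in\cF^+$ and all $i$, the set $W_i$ is a $k_i$-state with respect to $f_i$. Each $(E_j,k_j,\cL_j)$ is a piece, and its function in (P1) is $f_j$.
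\end{claim}

\begin{proof}[Proof of Claim \ref{clm:parts}]
If the core of a flower $Z\in\cG$ meets $E_i$, then (S2) and Lemma~\ref{lem:core} show that $Z_i$ is a $k_i$-flower for $f_i$ with core $C(Z)\cap E_i$. For every $W\in\cG$, the set $W_i$ is such a flower $Z_i$ or one of its matchings. Indeed, this holds for some $W$ since $\cF$ covers $H$. It passes between adjacent states $X$ and $X+h$, since either $h\in E_i\cap C(X+h)$ or the two states agree on $E_i$. This proves the first assertion. With $\cG=\cF$, it also shows that $\cN_{E_j}$ is a network for $f_j$ which covers $E_j$.

Let $Z\in\cF$ be a flower whose core meets $E_j$, and put $T=Z\sm E_j$. Then
\[
2k_j+1=\rho(Z_j|T)\leq r(E_j|G\cup T)\leq r(E_j|F\cup T)=2k_j+1.
\]
Hence $\rho(\cdot|T)=f_j$ on subsets of $E_j$. The case $T=T^j$, together with (S1), completes the proof of (P1). If the core of a flower of $\cN$ meets $E_j$, then its intersection with $H$ is such a flower $Z$, by Lemma~\ref{lem:core} and (P2) for $H$. So (P2) holds for $E_j$. Finally, $f_j(E_j)=2k_j+1$.
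\end{proof}

Put $\kappa=k-\sum_ik_i$. By Claim~\ref{clm:parts}, every matching of $\cF^+$ has exactly $\kappa$ active indices. For $A\subseteq E_i$, the flat $Q(A,F\cup T)$ is the same for all $i$-frames $T$, by \eqref{eq:Q}. We denote it by $Q(A)$. Thus $r(A|Q(A))=f_i(A)$. If $J$ is a set of indices which are active in $W$, we put $Q_J(W)=\bigcup_{i\in J}Q(W_i)$. We write $Q_\act(W)$ when $J$ consists of all active indices.

\begin{claim}\label{clm:lower}
If $J$ is a set of active indices of a matching $X\in\cG$, then $r(Q_J(X)|R)\geq|J|$. If equality holds, then $Q_J(X)\subseteq\cl(R\cup X_J)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{clm:lower}]
Both assertions follow from
\[
\sum_{i\in J}(2k_i+2)=r(X_J|R)\leq r(X_J\cup Q_J(X)|R)\leq r(Q_J(X)|R)+\sum_{i\in J}(2k_i+1).\qedhere
\]
\end{proof}

\begin{claim}\label{clm:flower}
Let $Z\in\cG$ be a flower and let $I=\{i:C(Z)\cap E_i\neq\emptyset\}$. Then, for all $a\in I$,
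\[
r(Q_I(Z)|R)=r(Q_{I-a}(Z)|R)=|I|-1.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{clm:flower}]
We first show that
\begin{equation}\label{eq:avoid}
Q(Z_i)\subseteq\cl(F\cup(Z\sm E_l))\quad\text{for all }i,l\in I.
\end{equation}
For $l=i$ this holds because $Z\sm E_i$ is an $i$-frame. For $l\neq i$ we use the sets in (S3). Since $Z^s\sm E_i$ is an $i$-frame, $Q(Z_i)\subseteq\cl(F\cup Z^s)$ for all $s$. The last equality in (S3) and \eqref{eq:Q} give $Q(Z_i)\subseteq\cl(F\cup(D^t\sm E_l))$. The first equality in (S3) says that $h_s$ and $Z^s$ are skew over $F\cup(Z^s\sm E_l)$. Hence Lemma~\ref{lem:skew}(b) gives
\[
\cl(F\cup Z^s)\cap\cl(F\cup(D^s\sm E_l))=\cl(F\cup(Z^s\sm E_l)).
\]
As $Z^s\subseteq D^{s-1}$, we obtain \eqref{eq:avoid} by downward induction on $s$.

The set $Z_I$ contains the core of $Z$ and no set $Z_{I-i}$ with $i\in I$ does. So $r(Z_i|R\cup Z_{I-i})=2k_i+1$, and \eqref{eq:Q} gives $Q(Z_i)\subseteq\cl(R\cup Z_{I-i})$. Therefore $Q_I(Z)\subseteq\cl(R\cup Z_I)$. By submodularity and \eqref{eq:avoid},
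\[
r(Z_I|R\cup Q_I(Z))\geq\sum_{l\in I}r(Z_l|F\cup(Z\sm E_l))=\sum_{l\in I}(2k_l+1).
\]
Since $r(Z_I|R)=\sum_{l\in I}(2k_l+2)-1$, we deduce that $r(Q_I(Z)|R)\leq|I|-1$. On the other hand, Claim~\ref{clm:lower} applied to $Z-h$ with $h\in C(Z)\cap E_a$ gives $r(Q_{I-a}(Z)|R)\geq|I|-1$.
\end{proof}

If $Z=X+h$ with $h\in E_a$, then $Q_\act(Z)=Q_\act(X)\cup Q(Z_a)$. By Claim~\ref{clm:flower}, $Q(Z_a)$ is spanned by $R\cup Q_\act(X)$. Since $\cG$ is connected, the flat $\cl(R\cup Q_\act(W))$ is the same for all $W\in\cG$. We define
\[
K'=\cl(K\cup Q_\act(W)),\qquad W\in\cF.
\]
As $\cF\subseteq\cF^+$ and $K\subseteq\cl(F)$, we have $\cl(R\cup Q_\act(W))=\cl(R\cup K')$ for all $W\in\cG$.

\begin{claim}\label{clm:rank}
$r(K'|K)=\kappa$.
\end{claim}

\begin{proof}[Proof of Claim \ref{clm:rank}]
Call a set $J$ of active indices of a matching $X\in\cF$ \emph{tight} if $r(Q_J(X)|K)=|J|$. By Claim~\ref{clm:lower} and submodularity, a union of tight sets is tight. Let $J(X)$ be the largest tight set and $U(X)$ be the set of remaining active indices. We must show that $U(X)=\emptyset$.

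Let $Z=X+h=X'+h'$ be a flower of $\cF$, where $X,X'$ are matchings, $h\in E_a$ and $h'\in E_b$. Define $I$ as in Claim~\ref{clm:flower}. That claim shows that $I-a\subseteq J(X)$, so $U(X)\cap I=\emptyset$. It also shows that $Q(Z_a)\subseteq\cl(K\cup Q_{J(X)}(X))$. Hence $(J(X)+a)-b$ is tight for $X'$, and $U(X')\subseteq U(X)$. By symmetry and connectivity, $U(X)$ does not depend on $X$. Since $\cF$ covers $H$, every index lies in the set $I$ of some flower of $\cF$. Thus $U(X)=\emptyset$.
\end{proof}

Every matching $X\in\cG$ now satisfies $r(Q_\act(X)|R)=r(K'|R)\leq\kappa$. By Claim~\ref{clm:lower}, $r(K'|R)=\kappa$ and
\begin{equation}\label{eq:span}
K'\subseteq\cl(R\cup X_\act).
\end{equation}
Hence every $W\in\cG$ satisfies $r(W|R\cup K')=|W|+k-\kappa=\sum_i(|W_i|+k_i)$. We also have $r(W_i|R\cup K')\leq|W_i|+k_i$ for all $i$. This is trivial when $|W_i|=k_i$, and holds when $i$ is active because $Q(W_i)\subseteq\cl(R\cup K')$. It follows that
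\begin{equation}\label{eq:blocks}
r(W_i|R\cup K')=|W_i|+k_i\text{ for all $i$, and }W_1,\dots,W_m\text{ are skew over }R\cup K'.
\end{equation}

We can now check that $K'$ is a kernel of $(E_j,k_j,\cL_j)$. Condition (K1) follows from \eqref{eq:span}, with $R=F$ for the pairs of the first kind in \eqref{eq:list}, and with $R=K$ and $X=X^j$ for those of the second kind. Condition (K3) follows from \eqref{eq:blocks} with $R=K$. For (K4), let $W\in\cN$. Then $K'\subseteq\cl(K\cup(W\cap H))\subseteq\cl(W)$, so $W\cap H$ and $W\sm H$ are skew over $K'$ by Lemma~\ref{lem:skew}(a). Together with \eqref{eq:blocks}, this shows that $(E_j,K')$ separates $\cN$.

It remains to prove (K2). Suppose that $A\subseteq E_j$ has rank $f_j(A)$ over the first set of every pair in $\cL_j$. By (K1), $r(A|K')\geq f_j(A)$, so it will suffice to show that $Q(A)\subseteq K'$.

The set $T^j$ is a matching for $\rho$, and $\rho(A|T^j)=f_j(A)$. Hence the pairs of the second kind give $r(A\cup T^j|F')=\rho(A\cup T^j)$ for all $(F',G')\in\cL$. Condition (K2) for $K$ now gives $r(A|K\cup T^j)=f_j(A)$. By \eqref{eq:Q},
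\begin{equation}\label{eq:first}
Q(A)\subseteq\cl(K\cup T^j).
\end{equation}

The pairs of the first kind, with (S1) and \eqref{eq:Q}, give $Q(A)\subseteq\cl(F\cup X_\act)$ for every matching $X\in\cF^j$. For $W\in\cF^j$, consider the family of all index sets $J$ with $Q(A)\subseteq\cl(F\cup K'\cup W_J)$. By \eqref{eq:blocks} and Lemma~\ref{lem:skew}(b), this family is closed under intersection. It is the same for a flower $Z$ as for a matching $X\subseteq Z$, since these two results also give
\[
\cl(F\cup K'\cup Z_J)\cap\cl(F\cup K'\cup X)=\cl(F\cup K'\cup X_J).
\]
So the family does not depend on $W$, and it contains the set of active indices of every matching of $\cF^j$. By (S1) and (S2), no index is active in all of these matchings. Hence the family contains $\emptyset$, that is,
\begin{equation}\label{eq:second}
Q(A)\subseteq\cl(F\cup K').
\end{equation}

Finally, $T^j$ and $F$ are skew over $K$, since $f(T^j)=2|T^j|$, and $K'\subseteq\cl(K\cup T^j)$ by \eqref{eq:span}. Lemma~\ref{lem:skew}(b) shows that the right sides of \eqref{eq:first} and \eqref{eq:second} intersect in $K'$. Thus $Q(A)\subseteq K'$.
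\end{proof}

\section{The algorithm}\label{sec:alg}

We first solve the problem when every line can be exposed, and then reduce the general case to this one.

\begin{theorem}\label{thm:exposed}
Suppose that $\cM$ is admissible and that, for each $g\in E$, we are given a $k_0$-matching $X_g$ which exposes $g$. Then in polynomial time we can find a $(k_0+1)$-matching or determine that none exists.
\end{theorem}

We may assume that $E\neq\emptyset$, and we stop whenever a $(k_0+1)$-matching appears. The sets $X_g+g$ are then flowers. Lemma~\ref{lem:sync}(b) allows us to include them in a network $\cN$ of polynomial size, which covers $E$.

The algorithm proceeds in \emph{rounds}. A round starts at the root and treats each piece $(H,k,\cL)$ as follows.
\begin{enumerate}
\item[1.] If $r(H|F)=2k+1$ for all $(F,G)\in\cL$, then the piece is a \emph{leaf} and there is nothing to do.
\item[2.] Otherwise choose $(F,G)\in\cL$ with $r(H|F)\geq2k+2$. If $H\neq E$, add elements of $G$ to $F$ one at a time until $r(H|F)=2k+2$, which is possible by (P3). Apply the splitting procedure to $r(\cdot|F)$, $H$ and $\cN_H$.
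\item[3.] If the procedure returns classes, treat each of the pieces $(E_j,k_j,\cL_j)$ in turn. If it returns a $(k+1)$-matching $Y$ for $r(\cdot|F)$, end the round. We then say that the round \emph{fails} at this piece.
\end{enumerate}
Proposition~\ref{prop:kernel} assigns a kernel to every piece which occurs.

\begin{lemma}\label{lem:success}
If a round does not fail, then $\nu(E)=k_0$.
\end{lemma}

\begin{proof}
We show by induction on $|H|$ that every piece $(H,k,\cL)$ of the round, with kernel $K$, satisfies
\[
r(Y|K)\leq|Y|+k\quad\text{for all }Y\subseteq H.
\]
At a leaf we have $\rho(H)=2k+1$, since $H$ contains a flower for $\rho$. So $r(H|K)=2k+1$ by (K2), and $r(Y|K)\leq\min\{2|Y|,2k+1\}\leq|Y|+k$. At any other piece, Proposition~\ref{prop:kernel} and induction give
\[
r(Y|K)\leq r(K'|K)+\sum_jr(Y\cap E_j|K')\leq k-\sum_jk_j+\sum_j(|Y\cap E_j|+k_j)=|Y|+k.
\]
At the root this shows that every matching $Y$ satisfies $2|Y|\leq|Y|+k_0$.
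\end{proof}

If a round fails at the root, then we have found a $(k_0+1)$-matching. Suppose that it fails at another piece $(H,k,\cL)$, with kernel $K$. Then $F\cup Y$ spans $H$, so $\rho(Y)=\rho(H)=2k+1$. Choose a flower $Z\in\cN$ whose core meets $H$. By (P2),
\[
Z^*=Y\cup(Z\sm H)
\]
is a $k_0$-flower. We use Lemma~\ref{lem:sync}(b) to extend $\cN$ to a network $\cN'$ which contains $Z^*$, and start a new round with $\cN'$.

We record two properties of $Z^*$. Since $K\subseteq\cl(F)$,
\begin{equation}\label{eq:broken}
r(Z^*\cap H|K)=2k+2\quad\text{and}\quad r(Z^*\cap H|K\cup(Z^*\sm H))\leq2k+1.
\end{equation}
So $(H,K)$ separates $\cN$ but not $\cN'$. In addition, (P2), (K3) and (K4) show that $Z\cap H$ has rank $2k+1$ both over $Z\sm H$ and over $K\cup(Z\sm H)$. As $K\subseteq\cl(Z)$, this gives
\begin{equation}\label{eq:outside}
K\subseteq\cl(Z\sm H)=\cl(Z^*\sm H).
\end{equation}

\begin{lemma}\label{lem:rounds}
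The number of rounds is $O(n^4)$.
\end{lemma}

\begin{proof}
We consider the two kinds of admissible matroid separately.

\medskip\noindent\emph{Case (A).} Put $\Lambda=\bigcap_{W\in\cN}\cl(W)$. The sets $H\subseteq E$ for which $(H,\Lambda)$ separates $\cN$ are closed under complements and intersections. So they are the unions of blocks of a partition $\cB$ of $E$, and for each $W\in\cN$ the sets $W\cap\beta$, $\beta\in\cB$, are skew over $\Lambda$. For $\beta\in\cB$ put
\[
P_\beta=\cl\Big(\bigcup_{W\in\cN}Q(W\cap\beta,\Lambda)\Big).
\]
As $\cN$ grows, $\Lambda$ can only shrink. While $\Lambda$ is fixed, $\cB$ can only become coarser. While both are fixed, the flats $P_\beta$ can only grow. All ranks are integers between $0$ and $2n$, so these data change $O(n^4)$ times. It will therefore suffice to show that, if $\cN\subseteq\cN'$ have the same data and $(H,K)$ separates $\cN$, then $(H,K)$ separates $\cN'$.

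Note that $K\subseteq\Lambda$. For $W\in\cN$ put $U=W\cap H$ and $U'=W\sm H$. Call a flat $P$ with $K\subseteq P\subseteq\cl(K\cup U)$ \emph{sufficient} for $W$ if $\Lambda\subseteq\cl(P\cup U')$. Every flat in this interval satisfies $r(U'|P)=r(U'|K\cup U)=r(\Lambda\cup U'|K\cup U)$. So, by \eqref{eq:Q}, it is sufficient if and only if it contains $Q(\Lambda\cup U',K\cup U)$. Hence there is a least sufficient flat $\pi(W)$.

Suppose that $W\subseteq\widehat W\in\cN$. Then $\pi(W)$ is sufficient for $\widehat W$, so $\pi(\widehat W)\subseteq\pi(W)$. Lemma~\ref{lem:skew}(b), applied to $U$ and $\widehat W\sm H$, gives
\[
\Lambda\subseteq\cl(K\cup U\cup U')\cap\cl(\pi(\widehat W)\cup(\widehat W\sm H))=\cl(\pi(\widehat W)\cup U').
\]
Thus $\pi(\widehat W)=\pi(W)$. Since $\cN$ is connected, $\pi=\pi(W)$ does not depend on $W$, and hence $\pi\subseteq\Lambda$. Interchanging $H$ and $E\sm H$ gives a second flat $\pi'\subseteq\Lambda$.

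By Lemma~\ref{lem:skew}(b), $\Lambda=\cl(\pi\cup\pi')$. By Lemma~\ref{lem:skew}(a), $\pi$ and $\pi'$ are skew over $K$, the sets $U$ and $U'$ are skew over $\Lambda$, and $U$ and $\pi'$ are skew over $\pi$. The second of these facts shows that $H$ is a union of blocks of $\cB$. The third, with \eqref{eq:Q}, shows that $P_\beta\subseteq\pi$ for all blocks $\beta\subseteq H$.

Now let $W\in\cN'$. As the flats $P_\beta$ are unchanged, $r(W\cap\beta|\pi)=r(W\cap\beta|\Lambda)$ for all blocks $\beta\subseteq H$. Hence
\[
r(W\cap H|K)\leq r(\pi|K)+\sum_{\beta\subseteq H}r(W\cap\beta|\Lambda).
\]
We add the corresponding inequality for $W\sm H$ and $\pi'$. As $\Lambda$ and $\cB$ are unchanged, we obtain
\[
r(W\cap H|K)+r(W\sm H|K)\leq r(\Lambda|K)+r(W|\Lambda)=r(W|K).
\]
So $(H,K)$ separates $\cN'$.

\medskip\noindent\emph{Case (B).} Here the extension has non-integral ranks. We use instead the resampling construction of Zhang and Yeung \cite{ZY}. Call random variables $\eta_0,(\eta_e)_{e\in E}$ \emph{feasible} for $\cN$ if $(\eta_0,(\eta_e)_{e\in W})$ has the same distribution as $(\xi_0,(\xi_e)_{e\in W})$ for all $W\in\cN$. Let $\Psi(\cN)$ be the maximum of $\Ent(\eta_E|\eta_0)$ over all feasible variables, which exists by compactness. Every line belongs to a state of $\cN$, so $0\leq\Psi(\cN)\leq2n$. We show that $\Psi(\cN)\geq\Psi(\cN')+1$ for consecutive rounds.

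Let $H,K,Z,Z^*$ be as in \eqref{eq:broken} and \eqref{eq:outside}, and let $\eta$ attain $\Psi(\cN')$. For each $W\in\cN$ we can write $\xi_K=\phi_W(\xi_0,\xi_W)$. Since adjacent states are nested and $\cN$ is connected, the variables $\phi_W(\eta_0,\eta_W)$ are all almost surely equal to one variable $\zeta$. Then $(\eta_0,\zeta,\eta_W)$ has the same distribution as $(\xi_0,\xi_K,\xi_W)$ for all $W\in\cN$. By \eqref{eq:outside}, this also holds for $W=Z^*$.

Obtain $\eta'$ by keeping $\eta_0$ and $\zeta$, and sampling $\eta'_H$ and $\eta'_{E\sm H}$ independently from the conditional distributions of $\eta_H$ and $\eta_{E\sm H}$ given $(\eta_0,\zeta)$. For $W\in\cN$, the variables $\eta_{W\cap H}$ and $\eta_{W\sm H}$ are already independent given $(\eta_0,\zeta)$, by (K4). So $(\eta_0,\zeta,\eta'_W)$ has the same distribution as $(\eta_0,\zeta,\eta_W)$. Hence $\eta'$ is feasible for $\cN$, and $\zeta$ is a function of $(\eta_0,\eta'_E)$. It follows that $\Ent(\eta'_E|\eta_0)-\Ent(\eta_E|\eta_0)$ is the mutual information of $\eta_H$ and $\eta_{E\sm H}$ given $(\eta_0,\zeta)$. This is at least the corresponding quantity for $Z^*\cap H$ and $Z^*\sm H$, which is at least one by \eqref{eq:broken}.
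\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exposed}]
Correctness follows from Lemma~\ref{lem:success}. Each round adds polynomially many states to $\cN$, so $|\cN|$ stays polynomial in $n$ by Lemma~\ref{lem:rounds}. Every splitting has at least two classes, so a round treats fewer than $2n$ pieces. By \eqref{eq:list}, $|\cL_j|\leq|\cL|+O(n^3)$, so all lists have length $O(n^4)$. Proposition~\ref{prop:split} now shows that each round takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma~\ref{lem:BL}, $\cM$ is admissible. It will suffice to show that, given a $k$-matching $X$, we can find a $(k+1)$-matching or determine that none exists.

We grow a set $S\subseteq E$, starting from $S=\emptyset$. Put $R=X\sm S$ and $k_0=k-|R|$. Call a $k$-matching $X'$ \emph{local} if $R\subseteq X'\subseteq R\cup S$. For each $g\in S$ we keep a local matching $X_g$ which exposes $g$. A local matching remains local when $S$ grows.

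We use Theorem~\ref{thm:exposed} to look for a $(k_0+1)$-matching $Y$ in each of the following instances, in order. Their matroids are admissible by Lemma~\ref{lem:adm}, and the lines of $S$ are exposed by the matchings $X_g\sm R$. (We regard contracted elements as loops.)
\begin{enumerate}
\item[(i)] The lines $S$ in $\cM/R$. If $Y$ exists, then $Y\cup R$ is a $(k+1)$-matching and we are done.
\item[(ii)] For each $g\in R$ and $b\in g$, the lines $S$ in the contraction of $\cM$ by $R-g$ and $b$. If $Y$ exists, then $Y\cup(R-g)$ is a $k$-matching which does not span $b$.
\item[(iii)] For each $g\in E\sm(R\cup S)$ and $b\in g$, the lines $S+\{b,c\}$ in $\cM/R$ with a new coloop $c$. The new line is exposed by $X\sm R$. If $Y$ exists, then it contains $\{b,c\}$ because (i) had no solution. Its other lines, together with $R$, form a $k$-matching which does not span $b$.
\end{enumerate}
If (ii) or (iii) succeeds, we add $g$ to $S$, take the matching just found as $X_g$, and start again from (i). This happens at most $n$ times.

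Suppose that none of the instances has a solution, but that $E$ contains a $(k+1)$-matching $Y$. Choose a local matching $X'$ with $|X'\cap Y|$ maximum. It exposes some $g\in Y$. We have $g\in S$ by (iii), and $X'+g$ is a flower by (i). Its core contains a line $x\notin Y$, and $X''=X'+g-x$ is a $k$-matching which fails to span some $b\in x$. If $x\in R$, then $X''\sm R$ solves the instance in (ii) for $x$ and $b$. So $x\in S$ and $X''$ is local. This contradicts the choice of $X'$, and hence $X$ is a maximum matching.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

\noindent 1. Suppose that the elements of $V$ are polynomials over a finite field, given by arithmetic circuits. Guo, Saxena and Sinhababu \cite{GSS} proved that testing such polynomials for algebraic independence is in $\mathsf{AM}\cap\mathsf{coAM}$. This class is closed under polynomial time Turing reductions. By Corollary~\ref{cor:alg}, it therefore contains the problem of deciding whether $t$ of the given pairs of polynomials form a matching. In particular, this problem is not NP-hard unless the polynomial hierarchy collapses. \\

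\noindent 2. The exponential lower bounds of \cite{JK,Lov3} hold for sparse paving matroids, and these have the $k$-fold circuit property for all $k\geq3$ by \cite[Proposition 4.7]{JNS}. So these properties cannot replace the hypothesis of Theorem~\ref{thm:main}. The double circuit property is weaker than pseudomodularity \cite{HK}, and our proof does not cover it because we need the flats $Q(A)$.

\begin{question}
Does Theorem~\ref{thm:main} hold for every restriction of a matroid all of whose contractions have the double circuit property?
\end{question}

\noindent 3. Algebraic matroids and entropic matroids are both \emph{almost entropic}, that is, their rank functions are limits of entropy functions \cite{Mat2}. We do not know whether Theorem~\ref{thm:main} extends to this family. Our two proofs of Lemma~\ref{lem:rounds} use integrality and exact conditional independence, respectively, and neither is available there. \\

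\noindent 4. We have made no attempt to minimise the running time, and we have not considered weights. It would be interesting to know whether the theorem of Iwata and Kobayashi \cite{IK} on weighted linear matroid matching also extends to algebraic matroids.

\begin{thebibliography}{99}

\bibitem{BL} A. Bj\"orner and L. Lov\'asz, Pseudomodular lattices and continuous matroids, \emph{Acta Sci. Math. (Szeged)} 51 (1987), 295--308.

\bibitem{DL} A. Dress and L. Lov\'asz, On some combinatorial properties of algebraic matroids, \emph{Combinatorica} 7 (1987), 39--48.

\bibitem{GS} H. N. Gabow and M. Stallmann, An augmenting path algorithm for linear matroid parity, \emph{Combinatorica} 6 (1986), 123--150.

\bibitem{GSS} Z. Guo, N. Saxena and A. Sinhababu, Algebraic dependencies and PSPACE algorithms in approximative complexity, in \emph{Proc. 33rd Computational Complexity Conference}, 2018.

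\bibitem{HI} K. Hamada and S. Iwata, A shortest augmenting path algorithm for linear matroid parity, arXiv:2610.03030.

\bibitem{HK} W. Hochst\"attler and W. Kern, Matroid matching in pseudomodular lattices, \emph{Combinatorica} 9 (1989), 145--152.

\bibitem{IK} S. Iwata and Y. Kobayashi, A weighted linear matroid parity algorithm, in \emph{Proc. 49th ACM Symposium on Theory of Computing}, 2017.

\bibitem{JNS} B. Jackson, A. Nixon and B. Smith, The $k$-fold circuit property for matroids, arXiv:2412.14782.

\bibitem{JK} P. M. Jensen and B. Korte, Complexity of matroid property algorithms, \emph{SIAM J. Comput.} 11 (1982), 184--190.

\bibitem{LSV} J. Lee, M. Sviridenko and J. Vondr\'ak, Matroid matching: the power of local search, \emph{SIAM J. Comput.} 42 (2013), 357--379.

\bibitem{Lov1} L. Lov\'asz, Selecting independent lines from a family of lines in a space, \emph{Acta Sci. Math. (Szeged)} 42 (1980), 121--131.

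\bibitem{Lov2} L. Lov\'asz, Matroid matching and some applications, \emph{J. Combin. Theory Ser. B} 28 (1980), 208--236.

\bibitem{Lov3} L. Lov\'asz, The matroid matching problem, in \emph{Algebraic Methods in Graph Theory}, North-Holland, 1981, 495--517.

\bibitem{MPS} M. Makai, G. Pap and J. Szab\'o, Matching problems in polymatroids without double circuits, in \emph{Proc. 12th Conference on Integer Programming and Combinatorial Optimization}, 2007.

\bibitem{Mat} F. Mat\'u\v{s}, Matroid representations by partitions, \emph{Discrete Math.} 203 (1999), 169--194.

\bibitem{Mat2} F. Mat\'u\v{s}, Algebraic matroids are almost entropic, \emph{Proc. Amer. Math. Soc.} 152 (2024), 1--6.

\bibitem{OV} J. B. Orlin and J. H. Vande Vate, Solving the linear matroid parity problem as a sequence of matroid intersection problems, \emph{Math. Programming} 47 (1990), 81--106.

\bibitem{Oxl} J. Oxley, \emph{Matroid Theory}, second edition, Oxford University Press, 2011.

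\bibitem{ZY} Z. Zhang and R. W. Yeung, On characterization of entropy function via information inequalities, \emph{IEEE Trans. Inform. Theory} 44 (1998), 1440--1452.

\end{thebibliography}

\end{document}
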